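\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\is}[2]{\langle #1,#2\rangle}

\title{A Berry--Esseen inequality for all marginals\\ of an arbitrary convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The central limit theorem for convex bodies says that most marginals are nearly Gaussian, but it does not say which. We prove that every isotropic convex body in $\R^n$, and every isotropic log-concave measure, has a decomposition of the identity $\Id=\sum c_ju_j\otimes u_j$ such that the marginal in any direction $\theta$ is within $C(\sum c_j|\is{\theta}{u_j}|^3)^{1/2}$ of the Gaussian law. The constant is universal and the exponent $1/2$ is optimal.

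Consequently, non-Gaussian behaviour is always caused by correlation with one of $O(n)$ fixed vectors, as it is for independent variables. We also show that every marginal is close to the sum of an independent Gaussian and a marginal spanned by boundedly many such vectors.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Notation}

We write $\is{\cdot}{\cdot}$ and $|\cdot|$ for the scalar product and the norm of $\R^n$. The operator norm of a matrix is $\|\cdot\|$ and its Hilbert--Schmidt norm is $\|\cdot\|_{HS}$. Symmetric matrices are ordered as quadratic forms. The letters $c,C$ denote positive universal constants, which may change from line to line.

A random vector is {\em log-concave} if it has a density with concave logarithm, and {\em isotropic} if it has mean zero and covariance $\Id$. The main example is the uniform distribution on a suitable affine image of a convex body. Throughout, $G$ is a standard Gaussian variable independent of everything else. We use the total variation distance $d_{TV}$ and the Kantorovich distance
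$$W(U,V)=\sup\{\E f(U)-\E f(V): f\hbox{ is $1$-Lipschitz}\}.$$
For an isotropic vector $X$ and a unit vector $\theta$ we put
$$d(\theta)=W(\is{X}{\theta},G).$$

For a finite Borel measure $\nu$ on the unit sphere $S^{n-1}$ let
$$M(\nu)=\int u\otimes u\,d\nu(u),\qquad L_\nu(x)=\int|\is{x}{u}|^3d\nu(u),\qquad \|x\|_\nu=L_\nu(x)^{1/3}.$$
We call $\nu$ a {\em frame} if $M(\nu)=\Id$. A frame has total mass $n$, and $\|\cdot\|_\nu$ is then a norm with $\|x\|_\nu\le|x|$. The counting measure on an orthonormal basis is a frame, and for it $L_\nu(\theta)$ is the Lyapunov sum $\sum|\theta_i|^3$.

\subsection{Results}

If an isotropic log-concave vector has independent coordinates, the classical Berry--Esseen inequality gives $d(\theta)\le C\sum|\theta_i|^3$. We look for an inequality of this kind with no assumption of independence or symmetry. A general body has no preferred basis, so we allow any frame. Even then the classical form fails.

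\begin{prop}\label{wishart}
For infinitely many $n$ there is an isotropic log-concave vector in $\R^n$ such that for every frame $\nu$ some unit vector $\theta$ satisfies
$$L_\nu(\theta)\le Cn^{-1/2}\quad\hbox{and}\quad d(\theta)\ge cn^{-1/4}.$$
\end{prop}

\begin{proof}
Take a large $k$ and $n=k(k+1)/2$. Identify $\R^n$ with the symmetric $k\times k$ matrices under the Hilbert--Schmidt norm. Let $\Gamma$ be a $k\times r$ standard Gaussian matrix, where $r=k+1$. The Wishart matrix $\Gamma\Gamma^*$ has density proportional to $e^{-\tr w/2}$ on the positive definite matrices $w$. Thus $X=(\Gamma\Gamma^*-r\,\Id)/\sqrt{2r}$ is log-concave. It is isotropic, since $\Var\is{\Gamma\Gamma^*}{u}=2r\|u\|_{HS}^2$.

Let $\theta=x\otimes x$ with $x\in S^{k-1}$. Then $S=\is X\theta$ is a normalized $\chi^2_r$ variable, so
$$\log\E e^{iS}=-\tfrac12-\tfrac i3\sqrt{2/r}+O(1/r)$$
and $d(\theta)\ge|\E\sin S|\ge ck^{-1/2}$.

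Now let $x$ be uniform on $S^{k-1}$. Split a unit $u\in\R^n$ into a traceless matrix and a multiple of $\Id$. The usual moment estimates for Gaussian quadratic forms give $\E|\is{ux}{x}|^3\le Ck^{-3}(1+|\tr u|^3)$. For a frame we have $\int|\tr u|^3d\nu\le\sqrt k\int(\tr u)^2d\nu=k^{3/2}$. Hence $\E L_\nu(x\otimes x)\le Ck^{-3}(n+k^{3/2})\le C/k$.
\end{proof}

So the most one can hope for is a bound by $\sqrt{L_\nu(\theta)}$. Our main result is that this bound always holds.

\begin{thm}\label{main}
For every isotropic log-concave vector $X$ in $\R^n$ there is a frame $\nu$ such that
$$W(\is{X}{\theta},G)\le C\Big(\int|\is{\theta}{u}|^3d\nu(u)\Big)^{1/2}\qquad\hbox{for every }\theta\in S^{n-1}.$$
\end{thm}

The frame can be taken finitely supported. Indeed, $L_\nu\ge n^{-1/2}$ on the sphere by H\"older's inequality, so a fine discretization of $\nu$, rescaled and completed by Fact \ref{frames}(a), changes only the constant.

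The same quantity controls dependence. A marginal with small $L_\nu$ is almost independent of every orthogonal marginal, Gaussian or not.

\begin{thm}\label{indep}
The frame in Theorem \ref{main} can be chosen so that, for all orthogonal unit vectors $\theta,\xi$,
$$d_{TV}\Big(\big(\is X\theta,\is X\xi\big),\big(G,\is X\xi\big)\Big)\le CL_\nu(\theta)^c.$$
\end{thm}

The one deep result we use is the recent solution of the Kannan--Lov\'asz--Simonovits conjecture, for which see Bizeul, Klartag and Lehec \cite{BKL} and Balasubramanian and Kasiviswanathan \cite{BK}.

\begin{thm}[\cite{BKL,BK}]\label{kls}
There is a universal $C_0\ge1$ such that $\Var f(X)\le C_0\E|\nabla f(X)|^2$ for every isotropic log-concave $X$ and every locally Lipschitz $f$ with $\E f(X)^2<\infty$.
\end{thm}

The next subsection describes earlier work and derives three corollaries. Section 2 gathers elementary facts. Section 3 constructs a frame for a single trilinear form. Section 4 sets up the process which reduces the general case to that one. Theorem \ref{main} is proved in Section 5 and Theorem \ref{indep} in Section 6.

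\subsection{Motivations}

Work on the central limit problem for convex bodies has followed two lines. The first treats a typical direction. Anttila, Ball and Perissinaki \cite{ABP} reduced this question to concentration of $|X|$, and Klartag \cite{K07} proved that most marginals of any isotropic log-concave vector are nearly Gaussian. For rates see \cite{BCG} and, after the thin-shell theorem \cite{KL}, the papers \cite{Hu,K26}. These results bound the measure of the exceptional set but do not locate it.

The second line names the good directions, at the price of assumptions on the body. Meckes and Meckes \cite{MM} treated bodies with the symmetries of the cube or of the simplex. Pilipczuk and Wojtaszczyk \cite{PW} proved that the absolute values of the coordinates on a generalized Orlicz ball are negatively associated, with the aim of bringing the limit theory of weakly dependent variables into convex geometry. The result closest to ours is due to Klartag \cite{K09}: for unconditional vectors the Kolmogorov distance to $G$ is at most $C\sum\theta_i^4$.

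Theorems \ref{main} and \ref{indep} carry the second line over to all convex bodies. For a random direction, or an unconditional body, the papers above give better rates. What is new is that every direction of every body is covered. For instance, a set of small measure may contain exponentially many almost orthogonal vectors, while the set of non-Gaussian directions contains only $O(n)$.

\begin{cor}\label{sieve}
Let $\theta_1,\ldots,\theta_N$ be unit vectors with $|\is{\theta_i}{\theta_j}|\le\delta$ for $i\ne j$. For every isotropic log-concave vector in $\R^n$,
$$\frac1N\sum_{j=1}^Nd(\theta_j)^2\le C\Big(\frac nN+\sqrt\delta\Big).$$
\end{cor}

Thus the central limit theorem for convex bodies needs no random direction. It holds along any list of $N\gg n$ almost orthogonal directions, fixed before the body is given.

\begin{proof}
Fix a unit $u$. Let $J$ be the set of those $j$ with $\is{\theta_j}{u}^2>2\delta$, and let $s=\sum_{j\in J}\is{\theta_j}u^2$. The Gram matrix of $(\theta_j)_{j\in J}$ has norm at most $1+\delta|J|$, so $s\le1+\delta|J|\le1+s/2$. Therefore $\sum_j|\is{\theta_j}u|^3\le2+\sqrt{2\delta}\sum_j\is{\theta_j}u^2$. Integrating against $\nu$ gives
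\begin{equation}\label{count}
\sum_{j=1}^NL_\nu(\theta_j)\le2n+\sqrt{2\delta}\,N,
\end{equation}
and Theorem \ref{main} finishes the proof.
\end{proof}

Next comes a Lindeberg condition for arbitrary bodies.

\begin{cor}\label{lind}
For every isotropic log-concave vector in $\R^n$ and every $\eps\in(0,1)$ there is a set $V$ of at most $Cn/\eps^2$ unit vectors such that, for unit $\theta$,
$$|\is\theta v|\le c\eps^4\ \hbox{ for all }v\in V\quad\Longrightarrow\quad d(\theta)\le\eps.$$
\end{cor}

The coordinate directions of the cube show that, for fixed small $\eps$, the order $n$ cannot be reduced.

\begin{proof}
For $\eta\in(0,1)$ let $V_\eta$ be a maximal subset of $\{\theta\in S^{n-1}:L_\nu(\theta)\ge\eta\}$ whose pairwise scalar products are at most $\eta^2/8$ in absolute value. By (\ref{count}) it has at most $4n/\eta$ elements. By maximality,
\begin{equation}\label{cover}
L_\nu(\theta)\ge\eta\quad\Longrightarrow\quad|\is\theta v|>\eta^2/8\ \hbox{ for some }v\in V_\eta.
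\end{equation}
Take $\eta=c\eps^2$ and apply Theorem \ref{main}.
\end{proof}

A weighted sum of independent variables consists of a few large terms and an independent, nearly Gaussian remainder. The same holds for all convex bodies.

\begin{cor}
Let $X$ be isotropic and log-concave in $\R^n$, and let $\eps\in(0,1)$. There is a set $V$ of at most $C\eps^{-C}n$ unit vectors with the following property. Each unit $\theta$ has an orthogonal decomposition $\theta=\theta'+\theta''$, with $\theta'$ in the span of at most $C\eps^{-C}$ elements of $V$, such that
$$W\big(\is X\theta,\ \is X{\theta'}+|\theta''|G\big)\le\eps.$$
\end{cor}

\begin{proof}
Let $V=V_\eta$, with $\eta$ chosen below. We build a subspace $E$, starting from $\{0\}$. At each stage $\theta'$ is the projection of $\theta$ onto $E$ and $\theta''=\theta-\theta'$. Suppose $|\theta''|>\eps/2$ and $L_\nu(\theta''/|\theta''|)\ge\eta$. Then (\ref{cover}) gives $v\in V$ with $|\is{\theta''}v|>\eps\eta^2/16$. Adding $v$ to $E$ lowers $|\theta''|^2$ by at least $\is{\theta''}v^2$, so this can happen at most $256\eps^{-2}\eta^{-4}$ times.

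If we stop with $|\theta''|\le\eps/2$, the distance in question is at most $2|\theta''|\le\eps$. Otherwise $L_\nu(\theta''/|\theta''|)<\eta$. For centered variables of variance one we have $W\le2\sqrt{d_{TV}}$. So Theorem \ref{indep}, or Theorem \ref{main} when $\theta'=0$, bounds the distance by $C\eta^c$. It remains to take $\eta=c\eps^C$.
\end{proof}

\section{Easy facts}

\subsection{Operations on frames}

Both $M(\nu)$ and $L_\nu$ are linear in $\nu$, so measures may be added and averaged freely. We need three further operations.

\begin{fact}\label{frames}
\begin{enumerate}
\item[(a)] If $M(\nu)\le\Id$, there is a frame $\nu'\ge\nu$.
\item[(b)] If $\nu$ is a frame and $R$ is a matrix, there is a measure $\nu'$ with $L_{\nu'}(x)=L_\nu(Rx)$ for all $x$ and $M(\nu')\le\|R\|R^*R$.
\item[(c)] If $\nu$ is a frame and $A\ge0$, there is a measure $\nu'$ with $L_{\nu'}(x)\ge L_\nu(A^{1/2}x)$ for all $x$ and $M(\nu')\le C(A+A^2)$.
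\end{enumerate}
\end{fact}

\begin{proof}
For (a), add atoms at the eigenvectors of $\Id-M(\nu)$. For (b), take the image of $|R^*u|^3d\nu(u)$ under $u\mapsto R^*u/|R^*u|$. Then $M(\nu')=\int|R^*u|\,R^*u\otimes R^*u\,d\nu\le\|R\|R^*R$.

For (c), let $P_0$ be the spectral projection of $A$ for $[0,2]$, and for $j\ge1$ let $P_j$ be the one for $(2^j,2^{j+1}]$. The triangle and H\"older inequalities give
$$L_\nu(A^{1/2}x)\le C\sum_j2^{j/2}L_\nu(A^{1/2}P_jx).$$
Applying (b) to each term, we get $M(\nu')\le C\sum_j2^jAP_j\le C(A+A^2)$.
\end{proof}

\subsection{Two lemmas on log-concave densities}

We use two standard facts, see \cite{BGVV}. A log-concave density on the line with variance $\sigma^2$ has supremum between $c/\sigma$ and $1/\sigma$. An isotropic log-concave density on the line or in the plane is bounded by $Ce^{-c|x|}$.

\begin{lemma}\label{negative}
Let $(S,Y)$ be log-concave in $\R\times\R^n$ and let $\sigma^2=\Var(S\mid Y)$. Then $\E\sigma^{-3/2}\le C(\E\sigma)^{-3/2}$.
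\end{lemma}

\begin{proof}
Let $p(s,y)$ be the density and let $\ell(y,h)$ be the length of $\{s:p(s,y)>e^{-h}\}$. This is the chord length of a convex set, so $\ell$ is concave on the convex set $D=\{\ell>0\}$. Put
$$i_k(y)=\int_{\{h:(y,h)\in D\}}\ell(y,h)^ke^{-h}dh,\qquad I_k=\int i_k(y)\,dy.$$
Then $i_1$ is the density of $Y$ and $i_0(y)=\sup_sp(s,y)$ almost everywhere. Hence $I_1=1$ and $c/\sigma\le i_0/i_1\le1/\sigma$. Also $I_0<\infty$, as $p$ decays exponentially. H\"older's inequality gives $i_2\ge i_1^2/i_0$ and $i_{-1/2}\ge i_0^{3/2}i_1^{-1/2}$. Therefore
$$I_2\ge\E\sigma,\qquad I_{-1/2}\ge c\,\E\sigma^{-3/2}.$$

Let $Z$ be the variable $\ell$ under the log-concave probability measure $I_0^{-1}e^{-h}\one_D\,dy\,dh$. Its tail $g(r)=\P(Z>r)$ is log-concave by Pr\'ekopa's theorem, and $g(0)=1$. So $g(r+r')\le g(r)g(r')$, and integration yields $\E Z^2\le2(\E Z)^2$, that is, $I_0I_2\le2$. By the Paley--Zygmund inequality $g(\E Z/2)\ge1/8$. Thus $g(\eps\,\E Z/2)\ge8^{-\eps}$ for $\eps\in(0,1)$, which implies $\E Z^{-1/2}\le C(\E Z)^{-1/2}$. This means $I_{-1/2}\le CI_0^{3/2}\le CI_2^{-3/2}$.
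\end{proof}

\begin{lemma}\label{fourier}
Let $U,V$ be isotropic and log-concave in $\R^2$. If their characteristic functions differ by at most $\eta(1+|\zeta|)^3$ at every $\zeta$, then $d_{TV}(U,V)\le C\eta^{1/7}$.
\end{lemma}

\begin{proof}
Assume $\eta<1$ and put $\delta=\eta^{1/7}$. The variation of a log-concave function along a line is at most twice its supremum there. So a shift by $h$ changes either density by at most $C|h|$ in $L^1$, and adding Gaussian noise of covariance $\delta^2\Id$ changes it by at most $C\delta$. By Fourier inversion the two smoothed densities differ by at most $C\eta\delta^{-5}$ at each point. Each has mass at most $C\delta$ outside the disc of radius $\delta^{-1/2}$. Altogether $d_{TV}(U,V)\le C(\delta+\eta\delta^{-6})$.
\end{proof}

\section{The case of a trilinear form}

The first obstacle to a Gaussian marginal is the third moment, which is a cubic form in the direction. We now find a frame controlling one such form. No convexity is involved here.

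Call a trilinear form $T$ on $\R^n$ {\em admissible} if fixing any one of its arguments at a unit vector leaves a bilinear form of Hilbert--Schmidt norm at most $1$.

\begin{thm}\label{tensor}
For every admissible $T$ there is a frame $\nu$ such that
$$T(x,y,z)^2\le3\,|x||y||z|\,\|x\|_\nu\|y\|_\nu\|z\|_\nu\qquad\hbox{for all }x,y,z\in\R^n.$$
One can choose $\nu$ as a Borel function of $T$.
\end{thm}

\begin{proof}
Let $\Omega$ be the set of triples $\omega=(x,y,z)$ of points of the closed unit ball. Put $\rho(\omega)=|x||y||z|$ and $g=T^2/\rho$, with $g=0$ where $\rho=0$. Since $|T|\le\rho$, the function $g$ is continuous. It is enough to find $\nu$ with $M(\nu)\le\Id$ and
\begin{equation}\label{additive}
g(x,y,z)\le L_\nu(x)+L_\nu(y)+L_\nu(z)\qquad\hbox{on }\Omega.
\end{equation}
Indeed, we can then enlarge $\nu$ to a frame and apply (\ref{additive}) to a small multiple of $(x/\|x\|_\nu,y/\|y\|_\nu,z/\|z\|_\nu)$.

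{\em Step 1: duality.} The measures with $M(\nu)\le\Id$ form a convex, weakly compact set. By the minimax theorem, (\ref{additive}) will follow if for every probability measure $\pi$ on $\Omega$ we prove $\int g\,d\pi\le\Phi(\Id)$, where
\begin{align*}
\Phi(B)&=\max\Big\{\int h\,d\nu:M(\nu)\le B\Big\},\\
h(w)&=\int\big(|\is xw|^3+|\is yw|^3+|\is zw|^3\big)\,d\pi.
\end{align*}
The function $\Phi$ is finite, concave and positively homogeneous on the matrices $B\ge0$. Let $Q_0$ be a supergradient of $\Phi$ at $\Id$. By homogeneity, $\Phi(\Id)=\tr Q_0$ and $\Phi(B)\le\tr(Q_0B)$. Taking $B=u\otimes u$ gives $0\le h(u)\le\is{Q_0u}u$ for unit $u$. So for $\eps>0$ the matrix $Q=Q_0+\eps\Id$ is positive definite, and
\begin{equation}\label{domination}
h(w)\le\is{Qw}w\,|w|\qquad\hbox{for all }w\in\R^n.
\end{equation}
It remains to show that $\int g\,d\pi\le\tr Q$.

{\em Step 2: a kernel.} Regard $T$ as an element of $(\R^n)^{\otimes3}$, and on this space consider
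$$\hat Q=Q\otimes\Id\otimes\Id+\Id\otimes Q\otimes\Id+\Id\otimes\Id\otimes Q.$$
Computing in an eigenbasis of $Q$ and using admissibility, we get $\is{\hat QT}T\le3\tr Q$. Write $x_s=e^{-sQ}x$, and similarly $y_s,z_s$. Since $\hat Q^{-1}=\int_0^\infty(e^{-sQ})^{\otimes3}ds$, the symmetric kernel
$$K(\omega,\omega')=\is{\hat Q^{-1}(x\otimes y\otimes z)}{x'\otimes y'\otimes z'}$$
equals $\int_0^\infty\is{x_s}{x'}\is{y_s}{y'}\is{z_s}{z'}\,ds$. By (\ref{domination}) we have $h(x_s)\le-\frac13\frac d{ds}|x_s|^3$, and so $\int_0^\infty h(x_s)\,ds\le|x|^3/3$. H\"older's inequality, first in $\omega'$ and then in $s$, now gives
\begin{equation}\label{rows}
\int|K(\omega,\omega')|\,d\pi(\omega')\le\int_0^\infty\big(h(x_s)h(y_s)h(z_s)\big)^{1/3}ds\le\frac{\rho(\omega)}3.
\end{equation}

{\em Step 3: conclusion.} Let $b=T/\rho$, with $b=0$ where $\rho=0$. Then $g=bT=b^2\rho$. We use the Cauchy--Schwarz inequality, then $2|b(\omega)b(\omega')|\le b(\omega)^2+b(\omega')^2$ and (\ref{rows}):
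\begin{align*}
\Big(\int g\,d\pi\Big)^2&=\Big\langle T,\int b\;x\otimes y\otimes z\,d\pi\Big\rangle^2\\
&\le\is{\hat QT}T\iint b(\omega)b(\omega')K(\omega,\omega')\,d\pi\,d\pi\le\tr Q\int g\,d\pi.
\end{align*}
This proves (\ref{additive}).

Finally, the pairs $(T,\nu)$ with $T$ admissible and $\nu$ a frame satisfying the conclusion form a compact metrizable set. Its projection onto the first coordinate therefore has a Borel section.
\end{proof}

\section{The general case --- preliminaries}

\subsection{Idea of the proof}

We reveal $X$ gradually through Gaussian noise. At each time we replace the conditional law of $\is X\theta$ by the Gaussian law with the same mean and variance. The resulting mixture is the law of $G$ at time zero and tends to the law of $\is X\theta$. By It\^o's formula, the error accumulated on the way is governed by the third moments of the conditional laws. Theorem \ref{tensor} supplies a random frame for these at every time, and $\nu$ is a weighted average of linear images of those frames.

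Two things need care. The conditional variance appears in a denominator, which is handled by Lemma \ref{negative}. Also, at a small time $t$ the conditional covariance may have eigenvalues as large as $1/t$. Using only this bound would leave a divergent integral. Theorem \ref{kls} shows that a fixed direction puts little weight on these eigenvalues, and the singularity drops to $t^{-11/12}$.

The process is Eldan's stochastic localization \cite{E}, and the role of third moments in it goes back to that paper. It was applied to other central limit problems in \cite{EMZ,JLV}.

\subsection{Definitions}

From now on $X$ is isotropic and log-concave. Let $Y_t=tX+B_t$, where $B$ is a standard Brownian motion in $\R^n$ independent of $X$. We write $\E_t$ and $\Cov_t$ for expectation and covariance given $(Y_s)_{s\le t}$, and put
\begin{gather*}
a_t=\E_tX,\qquad A_t=\Cov_t(X),\\
\kappa_t(u,v,w)=\E_t\is{X-a_t}u\is{X-a_t}v\is{X-a_t}w.
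\end{gather*}
We identify the linear form $\kappa_t(u,v,\cdot)$ with a vector $\kappa_t(u,v)$, and do the same for other trilinear forms.

The following facts are standard, see \cite{KLsurvey}. The conditional density of $X$ is proportional to the original one multiplied by $e^{\is{Y_t}x-t|x|^2/2}$. It is log-concave, and $0<A_t\le\Id/t$. The process $\tilde B_t=Y_t-\int_0^ta_s\,ds$ is a Brownian motion, and for $g$ of polynomial growth
\begin{equation}\label{filter}
d\,\E_tg(X)=\is{\Cov_t(g(X),X)}{d\tilde B_t}.
\end{equation}
In particular,
\begin{equation}\label{sde}
da_t=A_t\,d\tilde B_t,\qquad d\is{A_tu}v=\is{\kappa_t(u,v)}{d\tilde B_t}-\is{A_t^2u}v\,dt.
\end{equation}

For a unit vector $\theta$ we use the notation
$$S=\is X\theta,\qquad m_t=\is{a_t}\theta,\qquad\sigma_t^2=\is{A_t\theta}\theta,\qquad q_t=|\kappa_t(\theta,\theta)|.$$
Finally, define $H_t$ by $\kappa_t(u,v,w)=H_t(A_t^{1/2}u,A_t^{1/2}v,A_t^{1/2}w)$.

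\subsection{The conditional moment lemmas}

\begin{lemma}\label{randomframe}
There is a jointly measurable family of random frames $\nu_t$ such that, with $\|\cdot\|_t=\|\cdot\|_{\nu_t}$, for all $x,y,z$ we have
\begin{align}
H_t(x,y,z)^2&\le C|x||y||z|\,\|x\|_t\|y\|_t\|z\|_t,\label{three}\\
|H_t(x,x)|&\le C|x|\,\|x\|_t.\label{two}
\end{align}
\end{lemma}

\begin{proof}
Conditionally, $Z=A_t^{-1/2}(X-a_t)$ is isotropic and log-concave, and $H_t$ is its tensor of third moments. For a unit $u$ and a symmetric matrix $R$, Theorem \ref{kls} gives
$$\is{H_t(u,\cdot,\cdot)}R=\Cov_t\big(\is Zu,\is{RZ}Z\big)\le2\sqrt{C_0}\,\|R\|_{HS}.$$
Hence $H_t/(2\sqrt{C_0})$ is admissible, and Theorem \ref{tensor} gives (\ref{three}). Inequality (\ref{two}) follows because $\|z\|_t\le|z|$.
\end{proof}

\begin{lemma}\label{early}
For every unit $\theta$ and $T\in(0,1]$,
\begin{gather*}
\E m_T^2=\int_0^T\E|A_t\theta|^2dt\le C_0T,\\
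\E|\sigma_T^2-1|\le C\sqrt T,\qquad\int_0^T\E q_t\,dt\le CT.
\end{gather*}
\end{lemma}

\begin{proof}
For bounded $\psi$ let $P\psi(x)=\E\psi(Tx+B_T)$. Gaussian integration by parts gives $\nabla P\psi(x)=\E\psi(Tx+B_T)B_T$, so $|\nabla P\psi|^2\le T\,P(\psi^2)$. By Theorem \ref{kls},
$$\Cov\big(g(X),\psi(Y_T)\big)^2=\Cov\big(g(X),P\psi(X)\big)^2\le C_0T\,\Var g(X)\;\E\psi(Y_T)^2.$$
Taking the supremum over $\psi$ and using (\ref{filter}), we get
\begin{equation}\label{reveal}
\int_0^T\E|\Cov_t(g(X),X)|^2dt=\Var\big(\E_Tg(X)\big)\le C_0T\,\Var g(X).
\end{equation}
For $g(X)=S$ this is the first claim. For the others take $g(X)=S^2$, whose variance is at most $C$. The second claim follows from $\sigma_T^2=\E_TS^2-m_T^2$. The third follows from
$$\kappa_t(\theta,\theta)=\Cov_t(S^2,X)-2m_tA_t\theta$$
and the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{variance}
For every unit $\theta$ and $t>0$ we have $\E\sigma_t^{-1}\le C\sqrt{1+t}$. For $t\le1$ we also have $\E\sigma_t^{-1}\one_{\{\sigma_t<1/2\}}\le Ct^{1/6}$.
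\end{lemma}

\begin{proof}
We have $\E\sigma_t^2=1-\int_0^t\E|A_s\theta|^2ds$, which is at least $1/2$ for $t\le1/(2C_0)$. As $|A_t\theta|^2\le\sigma_t^2/t$, the function $t\,\E\sigma_t^2$ is non-decreasing. So $\E\sigma_t^2\ge c/(1+t)$ for all $t$. On the other hand, $\E\sigma_t^4\le\min\{\E S^4,t^{-2}\}\le C/(1+t)^2$. By H\"older's inequality,
$$\E\sigma_t\ge(\E\sigma_t^2)^{3/2}(\E\sigma_t^4)^{-1/2}\ge c/\sqrt{1+t}.$$
The vector $(S,Y_t)$ is the image of $(X,B_t)$ under a linear surjection, so it is log-concave. Lemma \ref{negative} gives $\E\sigma_t^{-3/2}\le C(1+t)^{3/4}$. Both claims now follow from H\"older's inequality. For the second we also use $\P(\sigma_t<1/2)\le C\sqrt t$, which is a consequence of Lemma \ref{early}.
\end{proof}

\section{The Berry--Esseen theorem}

\subsection{Reduction to third moments}

\begin{lemma}\label{ito}
For every unit $\theta$ we have $d(\theta)\le C\int_0^\infty\E\Delta_t\,dt$, where
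$$\Delta_t=\frac{|\kappa_t(\theta,\theta,A_t\theta)|}{\sigma_t^2}+\frac{q_t^2}{\sigma_t^3}.$$
\end{lemma}

\begin{proof}
Let $f$ be $1$-Lipschitz and put $F(m,v)=\E f(m+\sqrt v\,G)$ for $v>0$. Then $\partial_vF=\frac12\partial_m^2F$, and $|\partial_m^kF|\le Cv^{-(k-1)/2}$ for $1\le k\le4$. Apply It\^o's formula to $F(m_t,\sigma_t^2)$, using (\ref{sde}). The term $\frac12\partial_m^2F\,|A_t\theta|^2$ cancels against $-\partial_vF\,|A_t\theta|^2$. The remaining drift is
$$\tfrac12\,\partial_m^3F\;\kappa_t(\theta,\theta,A_t\theta)+\tfrac18\,\partial_m^4F\;q_t^2,$$
and its absolute value is at most $C\Delta_t$. By (\ref{two}), $q_t\le Ct^{-1/2}\sigma_t^2$. So the stochastic integral has a bounded integrand on any $[\tau,T]\subset(0,\infty)$, and its mean is zero.

As $\tau\to0$, Lemma \ref{early} gives $\E F(m_\tau,\sigma_\tau^2)\to\E f(G)$. As $T\to\infty$,
$$|\E F(m_T,\sigma_T^2)-\E f(S)|\le\E|m_T-S|+\E\sigma_T\le2/\sqrt T\to0.\qedhere$$
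\end{proof}

In the rest of this section we write
$$x=A_t^{1/2}\theta,\qquad z=A_t^{3/2}\theta,$$
so that $|x|=\sigma_t$ and $|z|\le\sigma_t/t$. We have $\kappa_t(\theta,\theta,A_t\theta)=H_t(x,x,z)$ and $\kappa_t(\theta,\theta)=A_t^{1/2}H_t(x,x)$. Lemma \ref{randomframe} therefore gives
\begin{equation}\label{basic}
\frac{|\kappa_t(\theta,\theta,A_t\theta)|}{\sigma_t^2}\le C\,\frac{\|x\|_t\|z\|_t^{1/2}}{\sqrt{t\sigma_t}},\qquad q_t\le C\,\frac{\sigma_t\|x\|_t}{\sqrt t}.
\end{equation}
The frames $\nu_t$ and the matrices $A_t$ do not depend on $\theta$, and so neither will the measures we construct from them.

\subsection{Large times}

\begin{lemma}\label{large}
There is a measure $\nu^\infty$ with $M(\nu^\infty)\le C\,\Id$ such that $\int_1^\infty\E\Delta_t\,dt\le CL_{\nu^\infty}(\theta)^{1/2}$ for every unit $\theta$.
\end{lemma}

\begin{proof}
Let
$$U_t=\|(tA_t)^{1/2}\theta\|_t^3+\|(tA_t)^{3/2}\theta\|_t^3.$$
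Then $\|x\|_t\le t^{-1/2}U_t^{1/3}$ and $\|z\|_t\le t^{-3/2}U_t^{1/3}$. Since $\|x\|_t\le\sigma_t$, the second inequality in (\ref{basic}) gives $q_t^2/\sigma_t^3\le Ct^{-1}\sigma_t^{-1/2}\|x\|_t^{3/2}$. Together with the first one this yields
$$\Delta_t\le Ct^{-7/4}\sigma_t^{-1/2}U_t^{1/2}.$$
By Lemma \ref{variance}, $\E\Delta_t\le Ct^{-3/2}(\E U_t)^{1/2}$ for $t\ge1$. Hence
$$\int_1^\infty\E\Delta_t\,dt\le C\Big(\int_1^\infty t^{-3/2}\,\E U_t\,dt\Big)^{1/2}.$$
The matrix $tA_t$ is a contraction. So by Fact \ref{frames}(b), $U_t=L_{\nu_t'}(\theta)$ for a random measure with $M(\nu_t')\le2\,\Id$. Take $\nu^\infty=\int_1^\infty t^{-3/2}\,\E\nu_t'\,dt$.
\end{proof}

\subsection{Small times}

\begin{lemma}\label{small}
There is a measure $\nu^0$ with $M(\nu^0)\le C\,\Id$ such that $\int_0^1\E\Delta_t\,dt\le CL_{\nu^0}(\theta)^{1/2}$ for every unit $\theta$.
\end{lemma}

\begin{proof}
Let $w(t)=t^{-11/12}$. This function is decreasing and integrable on $(0,1]$, so it is a mixture of indicators of intervals $(0,T]$. Thus Lemma \ref{early}, which holds for all unit vectors, implies
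\begin{equation}\label{weighted}
\int_0^1w(t)\,\E A_t^2\,dt\le C\,\Id,\qquad\int_0^1w(t)\,\E q_t\,dt\le C.
\end{equation}

This time we put
$$U_t=\|A_t^{1/2}\theta\|_t^3+\|t^{5/6}A_t^{3/2}\theta\|_t^3,$$
so that $\|x\|_t\le U_t^{1/3}$ and $\|z\|_t\le t^{-5/6}U_t^{1/3}$. By (\ref{basic}), the first term of $\Delta_t$ is at most $Cw(t)\sigma_t^{-1/2}U_t^{1/2}$. In the second term we write $q_t^2=q_t^{1/2}q_t^{3/2}$ and apply (\ref{basic}) to the last factor only:
$$\frac{q_t^2}{\sigma_t^3}\le Ct^{-3/4}\Big(\frac{q_t}{\sigma_t^3}\Big)^{1/2}U_t^{1/2}=Cw(t)\Big(\frac{t^{1/3}q_t}{\sigma_t^3}\Big)^{1/2}U_t^{1/2}.$$
Consequently $\Delta_t\le Cw(t)(J_tU_t)^{1/2}$, where $J_t=\sigma_t^{-1}+t^{1/3}q_t\sigma_t^{-3}$.

To estimate $J_t$, note that $q_t\sigma_t^{-3}\le8q_t$ when $\sigma_t\ge1/2$, while $q_t\sigma_t^{-3}\le Ct^{-1/2}\sigma_t^{-1}$ always. By Lemma \ref{variance},
$$\E J_t\le C+8\,\E q_t+Ct^{-1/6}\,\E\sigma_t^{-1}\one_{\{\sigma_t<1/2\}}\le C+8\,\E q_t.$$
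So $\int_0^1w\,\E J_t\,dt\le C$ by (\ref{weighted}), and the Cauchy--Schwarz inequality gives
$$\int_0^1\E\Delta_t\,dt\le C\Big(\int_0^1w(t)\,\E U_t\,dt\Big)^{1/2}.$$

Apply Fact \ref{frames}(c) to the first summand of $U_t$, and Fact \ref{frames}(b) with $R=t^{5/6}A_t^{3/2}$ to the second. As $A_t\le\Id/t$, we have $\|R\|R^*R\le tA_t^3\le A_t^2$. We obtain a random measure $\nu_t'$ with $U_t\le L_{\nu_t'}(\theta)$ and $M(\nu_t')\le C(A_t+A_t^2)$. Take $\nu^0=\int_0^1w(t)\,\E\nu_t'\,dt$. Then $M(\nu^0)\le C\,\Id$, by (\ref{weighted}) and $\E A_t\le\Id$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Fact \ref{frames}(a) there is a frame $\nu\ge c(\nu^0+\nu^\infty)$. Lemmas \ref{ito}, \ref{large} and \ref{small} give $d(\theta)\le CL_\nu(\theta)^{1/2}$ for every unit $\theta$.
\end{proof}

\section{Approximate independence}

Let $\varphi(\zeta)=\E e^{i\is\zeta X}$. If $\is X\theta$ were Gaussian and independent of the orthogonal part of $X$, we would have $\partial_\theta\varphi(\zeta)=-\is\theta\zeta\varphi(\zeta)$. We prove an approximate form of this equation. The linear flow $R_t$ used below comes from the parallel coupling of Klartag and Lehec \cite{KL}.

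\begin{prop}\label{ode}
There is a frame $\nu$ such that for all unit $\theta$ and all $\zeta\in\R^n$,
$$|\partial_\theta\varphi(\zeta)+\is\theta\zeta\varphi(\zeta)|\le C(1+|\zeta|^2)\,L_\nu(\theta)^{1/26}.$$
\end{prop}

\begin{proof}
We extend all forms to complex vectors by multilinearity. Put
$$\varphi_t=\E_te^{i\is\zeta X},\qquad b_t=\E_t\big[Xe^{i\is\zeta X}\big]-a_t\varphi_t,\qquad D_t=b_t-i\varphi_tA_t\zeta.$$
The quantity to be estimated is $|\is\theta{D_0}|$. Conditionally, each unit marginal of $X-a_t$ has second moment at most $1/t$ and third absolute moment at most $Ct^{-3/2}$. Expanding $e^{i\is\zeta{X-a_t}}$ therefore gives
\begin{equation}\label{taylor}
|b_t|\le C|\zeta|t^{-1},\qquad|D_t|\le C\big(|\zeta|^2t^{-3/2}+|\zeta|^3t^{-2}\big).
\end{equation}

Fix $\tau\in(0,1)$. We have
$$\is\theta{D_0}-\E\is\theta{D_\tau}=\E m_\tau\varphi_\tau+i\,\E\varphi_\tau\is{(A_\tau-\Id)\theta}\zeta.$$
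By Lemma \ref{early} and polarization,
\begin{equation}\label{start}
|\is\theta{D_0}-\E\is\theta{D_\tau}|\le C(1+|\zeta|)\sqrt\tau.
\end{equation}

By (\ref{filter}), $d\varphi_t=\is{b_t}{d\tilde B_t}$. From this and (\ref{sde}), the drift of $b_t$ is $-A_tb_t$ and the drift of $\varphi_tA_t\zeta$ is $\kappa_t(\zeta,b_t)-\varphi_tA_t^2\zeta$. So the drift of $D_t$ equals $-A_tD_t-i\kappa_t(\zeta,b_t)$.

To remove the first term, solve $\frac d{dt}R_t=A_tR_t$ with $R_\tau=\Id$. Then $\|R_t\|\le t/\tau$, and $\is{R_t\theta}{D_t}$ has drift $-i\kappa_t(R_t\theta,\zeta,b_t)$. This process and its drift are bounded on each $[\tau,T]$. By (\ref{taylor}), the process tends to zero uniformly as $t\to\infty$. Hence
$$|\E\is\theta{D_\tau}|\le\int_\tau^\infty\E|\kappa_t(R_t\theta,\zeta,b_t)|\,dt.$$

The matrix $K_t=\tau t^{-1/2}A_t^{1/2}R_t$ is a contraction, and it depends on neither $\theta$ nor $\zeta$. We apply (\ref{three}), bounding $\|\cdot\|_t$ by $|\cdot|$ in the last two arguments:
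\begin{align*}
|\kappa_t(R_t\theta,\zeta,b_t)|&\le C\tau^{-1}t^{1/2}\,\|K_t\theta\|_t^{1/2}\,|A_t^{1/2}\zeta|\,|A_t^{1/2}b_t|\\
&\le C|\zeta|^2\tau^{-1}t^{-3/2}L_{\nu_t}(K_t\theta)^{1/6}.
\end{align*}
By Fact \ref{frames}(b), $L_{\nu_t}(K_t\theta)=L_{\nu_t'}(\theta)$ with $M(\nu_t')\le\Id$. Let $\nu^{(\tau)}$ be the average of $\E\nu_t'$ with respect to the probability measure $\frac12\sqrt\tau\,t^{-3/2}dt$ on $(\tau,\infty)$. Then $M(\nu^{(\tau)})\le\Id$, and by Jensen's inequality
$$|\E\is\theta{D_\tau}|\le C|\zeta|^2\tau^{-3/2}L_{\nu^{(\tau)}}(\theta)^{1/6}.$$

Choose a frame $\nu\ge\sum_{k\ge1}2^{-k}\nu^{(2^{-k})}$. For $\tau=2^{-k}$ we have $L_{\nu^{(\tau)}}\le L_\nu/\tau$, so with (\ref{start}) we obtain
$$|\is\theta{D_0}|\le C(1+|\zeta|^2)\big(\sqrt\tau+\tau^{-5/3}L_\nu(\theta)^{1/6}\big).$$
It remains to take $\tau$ of the order of $L_\nu(\theta)^{1/13}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{indep}]
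Let $\nu$ be the mean of the frames from Theorem \ref{main} and Proposition \ref{ode}. Both conclusions hold for $\nu$, with larger constants. Let $\theta,\xi$ be orthogonal unit vectors. Fix $r\in\R$ and put $g(s)=\varphi(s\theta+r\xi)$. By Proposition \ref{ode},
$$|g'(s)+sg(s)|\le C(1+s^2+r^2)L_\nu(\theta)^{1/26}.$$
Integrating the derivative of $e^{s^2/2}g(s)$, we get
$$|g(s)-e^{-s^2/2}g(0)|\le C|s|(1+s^2+r^2)L_\nu(\theta)^{1/26}.$$
The two terms on the left are the characteristic functions, at $(s,r)$, of $(\is X\theta,\is X\xi)$ and $(G,\is X\xi)$. Both vectors are isotropic and log-concave, so Lemma \ref{fourier} completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABP} M. Anttila, K. Ball, I. Perissinaki, The central limit problem for convex bodies, Trans. Amer. Math. Soc. 355 (2003).
\bibitem{BK} K. Balasubramanian, S. Kasiviswanathan, A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures, arXiv:2610.07728.
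\bibitem{BKL} P. Bizeul, B. Klartag, J. Lehec, Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture, arXiv:2610.05474.
\bibitem{BCG} S. Bobkov, G. Chistyakov, F. G\"otze, {\em Concentration and Gaussian Approximation for Randomized Sums}, Springer, 2023.
\bibitem{BGVV} S. Brazitikos, A. Giannopoulos, P. Valettas, B.-H. Vritsiou, {\em Geometry of Isotropic Convex Bodies}, Amer. Math. Soc., 2014.
\bibitem{E} R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, Geom. Funct. Anal. 23 (2013).
\bibitem{EMZ} R. Eldan, D. Mikulincer, A. Zhai, The CLT in high dimensions: quantitative bounds via martingale embedding, Ann. Probab. 48 (2020).
\bibitem{Hu} X. Hu, The optimal rate in the averaged random-marginal central limit theorem for log-concave measures, arXiv:2608.01081.
\bibitem{JLV} H. Jiang, Y. T. Lee, S. Vempala, A generalized central limit conjecture for convex bodies, in: {\em Geometric Aspects of Functional Analysis}, Springer, 2020.
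\bibitem{K07} B. Klartag, A central limit theorem for convex sets, Invent. Math. 168 (2007).
\bibitem{K09} B. Klartag, A Berry--Esseen type inequality for convex bodies with an unconditional basis, Probab. Theory Related Fields 145 (2009).
\bibitem{K26} B. Klartag, Revisiting the Bobkov--Chistyakov--G\"otze theorem on approximately Gaussian marginals, arXiv:2610.16740.
\bibitem{KLsurvey} B. Klartag, J. Lehec, Isoperimetric inequalities in high-dimensional convex sets, Bull. Amer. Math. Soc. 62 (2025).
\bibitem{KL} B. Klartag, J. Lehec, Thin-shell bounds via parallel coupling, arXiv:2507.15495.
\bibitem{MM} E. Meckes, M. Meckes, The central limit problem for random vectors with symmetries, J. Theoret. Probab. 20 (2007).
\bibitem{PW} M. Pilipczuk, J. O. Wojtaszczyk, The negative association property for the absolute values of random variables equidistributed on a generalized Orlicz ball, Positivity 12 (2008), 421--474.
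\end{thebibliography}

\end{document}
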